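\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\exc}{\le_{\rm exc}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[A second main theorem for foliations of codimension one]{A second main theorem and greatest common divisors for foliations of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a second main theorem, truncated at level one, for every integrable line subsheaf of the logarithmic cotangent bundle of a complex projective manifold. It includes the G.C.D. of the coefficients of the defining form, and its exceptional set does not depend on the entire curve. The main point is that the normal bundle of a foliation of codimension one is almost nonnegative on all tangent discs centered outside a hypersurface of bounded degree. This extends a theorem of McQuillan and Brunella from surfaces to all dimensions, with no hypothesis on the singularities. We deduce the Griffiths--Vojta inequality, and a G.C.D. inequality of Silverman's type, for maps of corank one annihilated by a rational symmetric differential. The proof replaces resolution of the foliation by a Monge--Amp\`ere equation.
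\end{abstract}
\thanks{2020 {\it Mathematics Subject Classification.} 32H30, 32S65, 32W20, 11J97.}
\maketitle

\section{Introduction and Statements}

Wang and Yasufuku \cite{WY} bounded greatest common divisors at integral points on the complement of $n+1$ numerically proportional divisors. The complex form of their result is the following; for semi-abelian varieties such a bound is due to Noguchi, Winkelmann and Yamanoi \cite{NWY}. The characteristic function $T_{Y,f}$ of a closed subscheme $Y$ plays the role of a logarithmic G.C.D., and $\exc$ denotes an inequality valid for all $r\ge 1$ outside a set of finite measure.

\begin{theorem}[Wang--Yasufuku \cite{WY}]\label{WYthm}
Let $D_1,\dots,D_{n+1}$ be effective Cartier divisors in general position on a Cohen--Macaulay complex projective variety $V$ of dimension $n$, each numerically equivalent to a positive multiple of an ample divisor $A$. Let $Y$ be a closed subscheme of codimension at least $2$ that avoids the points where $n$ of the $D_i$ meet. If $f:\CC\to V\setminus\bigcup D_i$ has Zariski-dense image, then $T_{Y,f}(r)\exc\epsilon T_{A,f}(r)$ for every $\epsilon>0$.
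\end{theorem}

Silverman \cite{Sil} showed that G.C.D. estimates are predicted by Vojta's conjecture on blowups. The complex version of the conjecture, which goes back to Griffiths, also covers curves that meet the divisor (see \cite{NW,Vojta}).

\begin{conjecture}[Griffiths--Vojta]\label{GV}
Let $X$ be a complex projective manifold, $D$ a simple normal crossing divisor, $A$ an ample divisor, and $\epsilon>0$. There is a proper Zariski closed set $Z$ such that
\[
T_{K_X+D,f}(r)\exc N^{(1)}_{D,f}(r)+\epsilon T_{A,f}(r)
\]
for every nonconstant holomorphic map $f:\CC\to X$ whose image is not contained in $Z$.
\end{conjecture}

Two proofs of the arithmetic conjecture for points of bounded degree have recently been announced; see \cite{OpenAI} and the account in \cite{Levin}. On the complex side, the inequality for Zariski-dense curves on surfaces is the subject of the recent preprint \cite{SMT2}; see also \cite{GGL2}. We use none of these results. To our knowledge, Conjecture \ref{GV} is open in every dimension $n\ge3$.

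Foliations are a central difficulty. Jet differentials force entire curves on a manifold of general type to satisfy differential equations \cite{Dem11}. The lemma on the logarithmic derivative then controls the direction tangent to a solution, but says nothing about the normal directions. For foliated surfaces, the missing inequality is the following.

\begin{theorem}[McQuillan \cite{McQ}, Brunella \cite{Bru}]\label{MB}
The normal bundle of a foliation with reduced singularities on a smooth projective surface has nonnegative degree on the Nevanlinna current of a Zariski-dense tangent entire curve.
\end{theorem}

The proofs rest on local models for reduced singularities, and Seidenberg's resolution theorem is needed to apply the result. The work of Gasbarri, Pacienza and Rousseau \cite{GPR} on maps from $\CC^{n-1}$, and of Deng \cite{Deng} on foliations by curves, also depends on restricting or resolving the singularities.

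Our main result treats foliations of codimension one in every dimension, with arbitrary singularities. A morphism $\lambda:\cL\to\Omega^1_X(\log D)$ from a line bundle is called \emph{integrable} if its local representatives satisfy $\lambda\wedge d\lambda=0$.

\begin{theorem}\label{main}
Let $X$ be a complex projective manifold, $D$ a simple normal crossing divisor, possibly empty, and $A$ an ample divisor. Let $\lambda:\cL\to\Omega^1_X(\log D)$ be nonzero and integrable, and let $Y$ be its zero scheme. For every $\epsilon>0$ there is a proper Zariski closed set $Z$ such that
\begin{equation}\label{eq:main}
T_{\cL,f}(r)+T_{Y,f}(r)\exc N^{(1)}_{D,f}(r)+\epsilon T_{A,f}(r)
\end{equation}
for every nonconstant holomorphic map $f:\CC\to X$ whose image is not contained in $Z$. If $f^*\lambda=0$, the term $N^{(1)}_{D,f}(r)$ can be omitted.
\end{theorem}

When $\cL$ is pulled back from an algebraic curve, \eqref{eq:main} comes down to Nevanlinna's second main theorem. In general the leaves are transcendental and there is no such curve. If $\cL$ is pseudo-effective, the first term can be dropped, and we obtain a G.C.D. estimate for curves that may meet $D$.

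\begin{cor}\label{gcdcurves}
If $\cL$ is pseudo-effective in Theorem \ref{main}, then, after enlarging $Z$,
\[
T_{Y,f}(r)\exc N^{(1)}_{D,f}(r)+\epsilon T_{A,f}(r).
\]
\end{cor}

The analogue of Conjecture \ref{GV} for equidimensional maps of maximal rank is classical \cite{GK}. We obtain it in corank one for the solutions of a first-order equation.

\begin{theorem}\label{corank}
Let $X$, $D$, $A$ be as in Theorem \ref{main}, with $n=\dim X\ge2$. Let $P$ be a nonzero rational section of $\operatorname{Sym}^k\Omega^1_X$ for some $k\ge1$. For every $\epsilon>0$ there is a proper Zariski closed set $Z$ such that
\[
T_{K_X+D,f}(r)\exc N^{(1)}_{D,f}(r)+\epsilon T_{A,f}(r)+O(\log r)
\]
for every holomorphic map $f:\CC^{n-1}\to X$ of generic rank $n-1$ with $f(0)\notin Z$ and $f^*P=0$.
\end{theorem}

\begin{cor}\label{gcdcorank}
In Theorem \ref{corank}, suppose that $K_X+D$ is pseudo-effective. Let $Y$ be a closed subscheme of codimension at least $2$ that contains no stratum of $D$. There is a constant $C=C(X,D,Y)$ such that, after enlarging $Z$,
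\[
T_{Y,f}(r)\exc C\,N^{(1)}_{D,f}(r)+\epsilon T_{A,f}(r)+O(\log r).
\]
\end{cor}

A stratum is an irreducible component of an intersection of components of $D$. By Mori's cone theorem, $K_X+D$ is nef whenever $D$ is a sum of $n+1$ ample divisors. Thus, for these maps, the divisors need be neither omitted nor numerically proportional.

We do not prove Conjecture \ref{GV} for arbitrary entire curves. Differential equations of higher order lead to foliations of higher codimension, and our argument uses codimension one in an essential way.

We now describe the method. Take $D=0$, put $N=\cL^{-1}$, and let $\eta=i\lambda\wedge\bar\lambda$, measured with a metric on $N$. We solve an equation of the form
\[
(\theta+dd^c\phi+e^{b-\phi}\eta)^n=e^{\phi}\mu .
\]
The extra term is modelled on the Higgs term of \cite{Simpson}, and it vanishes on tangent curves. A tangent disc on which $N$ is very negative then forces $\phi$ to be close to having a logarithmic pole, of a definite size, at its center. On the other hand, $\eta\wedge\eta=0$, so the mass of the extra term against $(\theta+dd^c\phi)^{n-1}$ is bounded. Integrability transfers this bound to a K\"ahler form determined by $b$. We choose that form to concentrate a mass comparable to $m^{-n}$ at each of $m^n$ points. Each pole contributes a fixed multiple of $m^{1-n}$, which is impossible for large $m$.

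Section \ref{background} contains the background. In Section \ref{reduction} we state the two estimates just described, Theorems \ref{mass} and \ref{pole}, and deduce the results above. The two estimates are proved in Sections \ref{masssec} and \ref{polesec}.

\section{Notation and Background Material}\label{background}

\subsection{Characteristic functions}
General references are \cite{NW} and \cite{Vojta}. We write $dd^c=i\partial\bar\partial$. The curvature form of a metric $e^{-\varphi}$ on a line bundle is $dd^c\varphi$.

A \emph{disc} in $X$ is a holomorphic map $f$ from a neighborhood of the closed unit disc $\overline\DD$ to $X$. Its \emph{center} is $f(0)$. For a smooth real $(1,1)$-form $\alpha$, put
\[
T(f,\alpha)=\frac1\pi\int_{\DD}\log\frac1{|z|}\;f^*\alpha .
\]
By Jensen's formula, if $f^*\alpha=dd^cv$, then $T(f,\alpha)$ is the mean of $v$ on $\partial\DD$ minus $v(0)$.

For a line bundle $L$ with curvature form $\alpha$, put $T(f,L)=\frac12T(f,\alpha)$. A change of metric alters this by an amount bounded independently of $f$. If $F$ is an effective divisor and $x\notin F$, then $T(f,F)$ is bounded below on the discs with center $x$. Consequently, if $A$ is big and $A'$ is ample, there are $k>0$ and a divisor $F$ such that
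\begin{equation}\label{eq:big}
T(f,A')\le kT(f,A)+O_x(1)\qquad\text{whenever } f(0)=x\notin F.
\end{equation}

For an entire curve, $T_{L,f}(r)=T(f(r\,\cdot),L)$. For a meromorphic map from $\CC^\ell$ that is holomorphic at $0$, the function $T_{L,f}(r)$ is the mean of the characteristic functions of its restrictions to the lines through $0$. The counting function of the reduced divisor $f^{-1}(D)$ is $N^{(1)}_{D,f}$. If a birational morphism pulls a subscheme $Y$ back to a Cartier divisor $E$, and $f'$ is the lift of $f$, then $T_{Y,f}=T_{E,f'}+O(1)$.

Let $f:\CC^\ell\to X$ be nonconstant and holomorphic, with image not contained in $D$. Measure $df$ with a metric on $T_X(-\log D)$. The lemma on the logarithmic derivative \cite{Vitter,NW} states that
\begin{equation}\label{eq:LLD}
\operatorname*{mean}_{|z|=r}\ \log^+\|df\|\exc O(\log^+T_{A,f}(r)+\log r+1).
\end{equation}
For $\ell=1$ the left side is therefore $\exc\epsilon T_{A,f}(r)$ for every $\epsilon>0$. Indeed, it is bounded if $f$ is algebraic, and otherwise $\log r=o(T_{A,f}(r))$.

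\subsection{Basic Propositions}

\begin{proposition}\label{recenter}
Let $f:\CC\to X$ be nonconstant, $a\in\CC$, and $A$ ample. For $r>|a|$, let $f_r$ be the composite of $f$ with a conformal map of $\DD$ onto $\{|z|<r\}$ sending $0$ to $a$. Then $T(f_r,L)=T_{L,f}(r)+o(T_{A,f}(r))$ for every line bundle $L$.
\end{proposition}

\begin{proof}
The two quantities are integrals of the same form against the Green functions $G_r(a,\cdot)$ and $G_r(0,\cdot)$ of $\{|z|<r\}$. By Harnack's inequality,
\[
|G_r(a,z)-G_r(0,z)|\le\frac{2|a|}{|z|-|a|}\,G_r(0,z)\qquad(|z|>|a|).
\]
On any fixed disc the difference is bounded in $L^1$ as $r\to\infty$. The assertion follows, since $T_{A,f}(r)\to\infty$.
\end{proof}

\begin{proposition}\label{LJ}
Let $\phi$ be smooth on $U=\{|w|\le r_0\}\subset\CC^n$, and let $\bar\phi(t)$ be its mean on the sphere $|w|=t$. Suppose that $dd^c\phi\le\Xi$ with $\Xi\ge0$. Then, for $0<r\le t\le t'\le r_0$,
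\[
\bar\phi(t')-\bar\phi(t)\le C_n\log\frac{t'}{t}\int_U\Xi\wedge\big(dd^c\log(r^2+|w|^2)\big)^{n-1},
\]
where $C_n$ depends only on $n$.
\end{proposition}

\begin{proof}
By Stokes' theorem and unitary invariance, there is $c_n>0$ such that
\[
\int_{|w|<t}dd^c\phi\wedge\big(dd^c\log(r^2+|w|^2)\big)^{n-1}
=c_n\,t\,\bar\phi'(t)\Big(\frac{t^2}{r^2+t^2}\Big)^{n-1}.
\]
The last factor is at least $2^{1-n}$ for $t\ge r$. Integrate against $dt/t$.
\end{proof}

\begin{proposition}\label{interpolation}
Let $m\ge1$ and $M=m^n$. There is a nonzero polynomial $\Delta$ on $(\CC^n)^M$ with the following property. If $\Delta(y_1,\dots,y_M)\ne0$, then the $y_i$ are distinct, and there is a polynomial map $F:\CC^n\to\CC^n$ with $F(y_i)=0$ and $dF(y_i)=\mathrm{Id}$ for all $i$, whose $j$-th component has leading form $x_j^{2mn}$.
\end{proposition}

\begin{proof}
Consider the linear map that sends a polynomial of degree less than $2m$ in each variable to its $1$-jets at the $y_i$. By Hermite interpolation, it is surjective when the $y_i$ form the grid $\{1,\dots,m\}^n$. Let $\Delta$ be a maximal minor that does not vanish there. Where $\Delta\ne0$, we can add such a polynomial to $x_j^{2mn}$ to obtain the required jets.
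\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{corank}}\label{reduction}

Let $X$ be a projective manifold of dimension $n\ge2$. Let $N$ be a line bundle with a smooth metric $e^{-\varphi}$ and curvature form $\nu$. Let $\lambda\in H^0(X,\Omega^1_X\otimes N)$ be nonzero and integrable. We scale $\lambda$ to have norm $1$ in this finite-dimensional space. Then
\[
\eta=e^{-\varphi}\,i\lambda\wedge\bar\lambda
\]
is a smooth semipositive $(1,1)$-form on $X$, and $\eta\wedge\eta=0$. We call $f$ \emph{tangent} if $f^*\lambda=0$. Fix a K\"ahler form $\omega$, and put
\[
\mathcal B=\{x\in X:\ T(f,\nu+2\omega)\text{ is unbounded below on tangent discs $f$ with center }x\}.
\]
The results of the introduction come from the following theorem.

\begin{theorem}\label{key}
The set $\mathcal B$ is contained in a hypersurface whose degree is bounded independently of $\lambda$.
\end{theorem}

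It is a consequence of the next two theorems.

\begin{theorem}\label{mass}
Let $\theta$ and $\sigma$ be K\"ahler forms and $b$ a smooth function with $\theta+dd^cb=\sigma+\nu$. For every smooth positive volume form $\mu$ there is a smooth function $\phi$ such that
\[
\Xi:=\theta+dd^c\phi+e^{b-\phi}\eta>0,\qquad \Xi^n=e^\phi\mu .
\]
It satisfies
\begin{equation}\label{eq:mass}
n\int_Xe^{b-\phi}\eta\wedge\sigma^{n-1}\le\int_Xe^\phi\mu .
\end{equation}
\end{theorem}

For the second theorem, fix a very ample line bundle with a metric whose curvature form $\kappa$ satisfies $\kappa>0$ and $\kappa+\nu\ge0$. Fix a nonzero section $s$ of it with $|s|^2\le\frac12$. For $0<\rho\le\frac12$ put
\begin{equation}\label{eq:data}
\theta=\omega+\nu+\kappa,\qquad g_\rho=\log(|s|^2+\rho),\qquad \kappa_\rho=\kappa+dd^cg_\rho .
\end{equation}
Then $\theta$ is K\"ahler, $g_\rho\le0$ and $\kappa_\rho\ge0$. We write $B(x,t)$ for the closed $\omega$-ball of radius $t$ about $x$.

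\begin{theorem}\label{pole}
There is $c\in(0,1)$, independent of $\lambda$, with the following property. Let $a\in\mathcal B$ with $s(a)\ne0$, and let $0<\delta<1$. If $\rho$ is sufficiently small, then every smooth function $\phi$ with
\begin{equation}\label{eq:sub}
\phi\le g_\rho,\qquad \theta+dd^c\phi+e^{-\phi}\eta\ge0
\end{equation}
satisfies $\phi\le c\log t$ on $B(a,t)$ for some $t\in(0,\delta)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{key}]
Fix a finite morphism $p:X\to\PP^n$. Let $R$ be a nonzero polynomial on $\CC^n\subset\PP^n$ that vanishes on the branch locus of $p$ and on $p(\{s=0\})$. Let $m$ be a large integer, and take $M$ and $\Delta$ from Proposition \ref{interpolation}. Let $d$ be the total degree of $\Delta(y_1,\dots,y_M)\prod_iR(y_i)$. We assume that $p(\mathcal B)\cap\CC^n$ lies on no hypersurface of degree at most $d$, and we show that $m$ is then bounded independently of $\lambda$. This will prove the theorem.

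By substituting one point at a time, we find $a_1,\dots,a_M\in\mathcal B$ such that this polynomial does not vanish at $(p(a_i))_i$. Take the corresponding map $F$. Then $w=F\circ p$ is a coordinate system at each $a_i$. Choose disjoint coordinate balls $U_i=\{|w|\le r_0\}$ about the $a_i$, with $r_0\le1$.

For $r>0$, the form $p^*dd^c\log(r^2+|F|^2)$ extends to a smooth semipositive form on $X$, because the leading forms of $F$ have no common zero at infinity. We can write it as
\[
\sigma_r=2mn\,p^*\omega_{FS}+dd^cb_r,\qquad \max_X b_r=0,
\]
where $\omega_{FS}=dd^c\log(1+|x|^2)$. Fix $\beta_0>0$ with $4n\beta_0\,p^*\omega_{FS}\le\omega$, and put $\beta=\beta_0/m$. Set
\[
b=g_\rho+\beta b_r,\qquad \sigma=\omega+\kappa+dd^cb\ \ge\ \tfrac12\omega+\beta\sigma_r .
\]
Choose $K$, independent of $\lambda$, with $\omega+\nu+\eta\le K\omega$ and $K\ge1$. Apply Theorem \ref{mass} with $\theta$ as in \eqref{eq:data} and
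\[
\mu=e^{-g_\rho}(K\omega+\kappa_\rho)^n.
\]
We record three properties of the solution $\phi$.

First, $\phi\le g_\rho$. Otherwise, at a maximum of $\phi-g_\rho$ we would have $e^{b-\phi}\le1$ and $dd^c\phi\le dd^cg_\rho$. Hence $\Xi\le K\omega+\kappa_\rho$ there, and the equation gives $e^{\phi-g_\rho}\le1$, a contradiction. Since $b\le0$, it follows that $\phi$ satisfies \eqref{eq:sub}. It also follows that $\int e^\phi\mu\le\int(K\omega+\kappa)^n$. By \eqref{eq:mass} and Stokes' theorem,
\begin{equation}\label{eq:upper}
\int_X\Xi\wedge\sigma^{n-1}\le C_1:=\int_X\theta\wedge(\omega+\kappa)^{n-1}+\int_X(K\omega+\kappa)^n .
\end{equation}

Second, $\int|\phi|\,\omega^n$ is bounded independently of $\rho$ and $r$. Indeed, \eqref{eq:mass} and $\sigma\ge\omega/2$ bound $\int e^{b-\phi}|\lambda|^2\omega^n$. By concavity of the logarithm, $\int(b-\phi+\log|\lambda|^2)\,\omega^n$ is bounded above. The functions $\log|\lambda|$ and $\log|s|$ are integrable. The functions $\beta b_r$ are $\omega$-plurisubharmonic with maximum $0$, so they are bounded in $L^1$. As $\phi\le0$, the claim follows.

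Third, $e^\phi\mu\ge\theta^n$ at a minimum of $\phi$. Hence $\phi\ge-C(\rho)$, with $C(\rho)$ independent of $r$.

We now choose the parameters. Let $\Lambda\ge1$ be such that $\{|w|\le t/\Lambda\}\subset B(a_i,t)$ in each $U_i$, for all small $t$. Take $\delta$ small, then $\rho$ so small that Theorem \ref{pole} applies at every $a_i$, and finally $r=\Lambda^{-1}e^{-C(\rho)/c}$. Theorem \ref{pole} gives $t_i<\delta$ with $\phi\le c\log t_i$ on $B(a_i,t_i)$. The third property shows that $t_i/\Lambda\ge r$.

By the second property, in each $U_i$ there is $t_i'\in[r_0/2,r_0]$ with $\bar\phi(t_i')\ge-C'$, where $C'$ is independent of $\delta$, $\rho$ and $r$. Since $dd^c\phi\le\Xi$, Proposition \ref{LJ} gives
\[
c\log\frac1{t_i}-C'\le C_n\log\frac{\Lambda}{t_i}\int_{U_i}\Xi\wedge\sigma_r^{n-1}.
\]
If $\delta$ is small enough, the integral is therefore at least $c/(2C_n)$. Sum over $i$, and use $\sigma\ge\beta\sigma_r$ and \eqref{eq:upper}. We obtain
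\[
m^n\Big(\frac{\beta_0}{m}\Big)^{n-1}\frac{c}{2C_n}\le C_1 .
\]
This bounds $m$ independently of $\lambda$.
\end{proof}

We next pass to logarithmic forms.

\begin{proposition}\label{logkey}
Let $D$ be a simple normal crossing divisor on a projective manifold $X$, and let $\lambda:\cL\to\Omega^1_X(\log D)$ be nonzero and integrable. Let $A$ be big and $\epsilon>0$. There is a proper Zariski closed set $Z\supset D$ such that, for each $x\notin Z$, the quantity $T(f,\cL)-\epsilon T(f,A)$ is bounded above on the tangent discs $f$ with center $x$.
\end{proposition}

\begin{proof}
If $\dim X=1$, tangent discs are constant, so let $\dim X\ge2$. By \eqref{eq:big} we may assume that $A$ is ample. Choose $m$ such that $\epsilon A-D/m$ is ample. By Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz}, there is a finite morphism $q:X'\to X$ from a projective manifold with $q^*D=mD'$ for an effective divisor $D'$. Pullbacks of logarithmic forms have at most simple poles. Thus $q^*\lambda$ is an integrable section of $\Omega^1_{X'}\otimes N$, where $N=q^*\cL^{-1}(D')$.

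Apply Theorem \ref{key} on $X'$, with $2\omega$ a positive curvature form of the ample class $q^*(\epsilon A-D/m)$. For a suitable metric on $N$ we have $\nu+2\omega=q^*\alpha$, where $\alpha$ is a curvature form of $\epsilon A-\cL$. Let $Z$ be a proper Zariski closed set containing $D$, the branch locus of $q$, and $q(\mathcal B)$.

Let $f$ be a tangent disc with center $x\notin Z$. Normalizing the pullback of $q$ gives a finite cover $v:\Sigma\to\DD$, unramified over $0$, and a tangent map $f':\Sigma\to X'$. For $y\in v^{-1}(0)$, let $u_y:\DD\to\Sigma$ be the universal covering of the component containing $y$, with $u_y(0)=y$. The Green function $G_y$ of that component is the pushforward of $\log(1/|z|)$ under $u_y$. Moreover, $\sum_yG_y=\log(1/|v|)$. By dominated convergence,
\[
(\deg q)\,T(f,\alpha)=\sum_y\frac1\pi\int_\Sigma G_y\,f'^*q^*\alpha
=\sum_y\lim_{t\uparrow1}T\big(f'\circ u_y(t\,\cdot),\,\nu+2\omega\big).
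\]
The discs on the right are tangent, and their centers lie in the finite set $q^{-1}(x)$, which misses $\mathcal B$. So the right side is bounded below independently of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $q:X'\to X$ be a birational morphism from a projective manifold such that $Y$ pulls back to a divisor $E$ and $D'=q^{-1}(D)_{\rm red}$ has simple normal crossings. Then $\lambda$ induces an integrable morphism
\[
\lambda':\cL':=q^*\cL(E)\to q^*\Omega^1_X(\log D)\to\Omega^1_{X'}(\log D').
\]
For $f$ not contained in a fixed proper Zariski closed set, the lift $f'$ satisfies
\[
T_{\cL',f'}=T_{\cL,f}+T_{Y,f}+O(1),\qquad N^{(1)}_{D',f'}=N^{(1)}_{D,f},
\]
and its ample characteristic functions are $O(T_{A,f})$.

Suppose that $f^*\lambda\ne0$. Then $f'^*\lambda'/dz$ is a nonzero meromorphic section of $f'^*\cL'^{-1}$. Its poles are simple and lie in $f^{-1}(D)$, and its norm is $O(\|df'\|)$. Jensen's formula and \eqref{eq:LLD} give \eqref{eq:main}.

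Suppose that $f^*\lambda=0$. Apply Proposition \ref{logkey} to $\lambda'$, $q^*A$ and $\epsilon/2$, and include the image of its exceptional set in $Z$. Choose $a$ with $f(a)\notin Z$. The discs $f'_r$ of Proposition \ref{recenter} are tangent and have the fixed center $f'(a)$. Hence $T_{\cL',f'}(r)\le\epsilon T_{A,f}(r)$ for all large $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gcdcurves}]
For rational $\epsilon>0$, a multiple of $\cL+\epsilon A$ is effective. So $T_{\cL,f}\ge-\epsilon T_{A,f}+O(1)$ unless $f$ lies in a fixed divisor. Now use \eqref{eq:main} and rescale $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corank}]
Choose a dense Zariski open set $U\subset X\setminus D$ on which $P$ is regular and nowhere zero. After shrinking $U$, the lines in $\Omega^1_{X,x}$ spanned by linear factors of $P_x$ form a finite \'etale cover of $U$, possibly empty. For each component $\Gamma$, take its closure in the bundle of lines in $\Omega^1_X(\log D)$ and resolve it without changing $\Gamma$. We obtain a generically finite morphism $q:X'\to X$, with $D'=q^{-1}(D)_{\rm red}$ of simple normal crossings, and an exact sequence of vector bundles
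\[
0\to\cL\to q^*\Omega^1_X(\log D)\to\mathcal Q\to0 .
\]
Let $\lambda:\cL\to\Omega^1_{X'}(\log D')$ be the induced morphism. If $\lambda$ is not integrable, shrink $U$ so that $\lambda\wedge d\lambda$ has no zero on $\Gamma$. If it is integrable, shrink $U$ so that $\Gamma$ misses the exceptional set of Proposition \ref{logkey} for $q^*A$ and $\epsilon/2$. Put $Z=X\setminus U$.

Let $f$ be as in the statement. Where $f$ is an immersion into $U$, the polynomial $P$ vanishes on its tangent hyperplane, so its conormal line is spanned by a factor of $P$. The conormal map thus gives a meromorphic lift $f':\CC^{n-1}\to X'$ for one of the components $\Gamma$. This lift is holomorphic at $0$, and $f'^*\lambda=0$. At an immersive point, $d\lambda$ vanishes on $\ker\lambda$, so $\lambda\wedge d\lambda$ vanishes there. By the choice of $U$, the form $\lambda$ is integrable. Apply Proposition \ref{logkey} on the lines through $0$ and average. This gives
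\[
T_{\cL,f'}(r)\le\tfrac\epsilon2T_{A,f}(r)+O(1).
\]

Pullback by $f$ kills $f'^*\cL$, so it maps $f'^*\mathcal Q$ to meromorphic $1$-forms on $\CC^{n-1}$. The determinant of this map is a nonzero meromorphic section of $f'^*(\det\mathcal Q)^{-1}$. It has at most simple poles, along $f^{-1}(D)$, and its norm is $O(\|df\|^{n-1})$. By Jensen's formula and \eqref{eq:LLD},
\[
T_{\det\mathcal Q,f'}(r)\exc N^{(1)}_{D,f}(r)+\tfrac\epsilon2T_{A,f}(r)+O(\log r).
\]
Add the two inequalities, and use $\cL\otimes\det\mathcal Q=q^*\mathcal O_X(K_X+D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gcdcorank}]
We follow the argument of \cite{Sil}. Take $q$, $E$ and $D'$ as in the proof of Theorem \ref{main}. The divisor $R=K_{X'}+D'-q^*(K_X+D)$ is effective. Let $E_0$ be a component of $E$. If $E_0\subset D'$, its coefficient in $R$ is its log discrepancy for $(X,D)$, which is positive because $q(E_0)$ is not a stratum. Otherwise its coefficient is its discrepancy for $X$, which is positive because $E_0$ is exceptional. Hence $E\le CR$ for some $C$.

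Apply Theorem \ref{corank} to $(X',D')$ and the lift $f'$. This lift may be only meromorphic, but it is holomorphic at $0$ once $Z$ is large enough, and both \eqref{eq:LLD} and the proof above hold for such maps. Since $K_X+D$ is pseudo-effective, the argument for Corollary \ref{gcdcurves} gives
\[
T_{R,f'}(r)\exc N^{(1)}_{D,f}(r)+(\epsilon/C)T_{A,f}(r)+O(\log r).
\]
Finally, $T_{Y,f}\le CT_{R,f'}+O(1)$.
\end{proof}

\begin{remark}
Integrability cannot be removed from Theorem \ref{key}. Let $X$ be the bundle of cotangent lines of a smooth compact arithmetic quotient of the $2$-ball that contains a totally geodesic curve. Let $\lambda$ be the contact form. The conormal lifts of the totally geodesic curves are tangent to $\lambda$, and they are Zariski dense because the commensurator is dense. On such a lift of genus $g$, the bundle $N$ has degree $1-g$, while an ample degree is $O(g-1)$. For small $\omega$, large discs in their universal covers show that all these curves lie in $\mathcal B$.
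\end{remark}

\section{Proof of Theorem \ref{mass}}\label{masssec}

\subsection{A Monge--Amp\`ere equation}
The estimates below are those of Aubin and Yau \cite{Aubin,Yau} and of B\l ocki \cite{Blocki}; see also \cite{GuanLi}. We give the details because the background form depends on the unknown function.

\begin{lemma}\label{MA}
Let $(X,\theta)$ be a compact K\"ahler manifold, $\xi\ge0$ a smooth $(1,1)$-form, and $\mu$ a smooth positive volume form. There is a smooth function $\phi$ with
\[
\theta+e^{-\phi}\xi+dd^c\phi>0,\qquad(\theta+e^{-\phi}\xi+dd^c\phi)^n=e^\phi\mu .
\]
\end{lemma}

\begin{proof}
We use the continuity method for the family $\tau\xi$, $0\le\tau\le1$. The case $\tau=0$ is the theorem of Aubin and Yau. Write $g$ for the metric $\theta$, and put
\[
\chi=\theta+\tau e^{-\phi}\xi,\quad h_{i\bar j}=\chi_{i\bar j}+\phi_{i\bar j},\quad
L=h^{i\bar j}\partial_i\partial_{\bar j},\quad \cF=\tr_hg .
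\]
The equation reads $\log(\det h/\det g)=\phi+F$ for a fixed smooth function $F$. Its linearization $L-1-\tau e^{-\phi}\tr_h\xi$ is invertible. So it suffices to prove a priori estimates uniform in $\tau$.

At a maximum of $\phi$ we have $e^\phi\mu\le(\theta+e^{-\phi}\xi)^n$, and at a minimum we have $e^\phi\mu\ge\theta^n$. Thus $|\phi|\le C$, and $\det h/\det g$ is bounded above and below. It follows that $\cF\ge1/C$. It also follows that an upper bound for $\cF$ at a point gives an upper bound for $h$ there. Since $\chi\ge\theta$,
\begin{equation}\label{eq:Lphi}
L\phi\le n-\cF .
\end{equation}
We compute with covariant derivatives for $g$, in a $g$-orthonormal frame in which $h$ is diagonal at the point considered.

\emph{The gradient.} Let $G=\sum_k|\phi_k|^2$ and $\gamma=e^{K(\max\phi-\phi)}$, with $K\ge1$. Consider a maximum of $\log G+\gamma$. We may assume that $G\ge1$ there. Differentiating the equation gives $\sum_ih^{i\bar i}\phi_{i\bar ik}=O(\sqrt G\,\cF)$, and therefore
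\[
LG\ge\sum_{i,k}h^{i\bar i}|\phi_{ki}|^2-CG\cF .
\]
At the maximum, $G_i=K\gamma G\phi_i$. Also $\sum_k\phi_{ki}\phi_{\bar k}=G_i-e_i$, where
\[
e_i=\sum_k\phi_{i\bar k}\phi_k=h_{i\bar i}\phi_i+O(\sqrt G).
\]
By Cauchy--Schwarz, $G\sum_k|\phi_{ki}|^2\ge|G_i|^2-2\operatorname{Re}(\overline{G_i}e_i)$. Put $S=\sum_ih^{i\bar i}|\phi_i|^2$. Since $\sum_ih^{i\bar i}|\phi_i|\le S+\cF$, we get
\[
L\log G\ge-2K\gamma-CK\gamma G^{-1/2}(S+\cF)-C\cF ,
\]
with $C\ge1$ independent of $K$. By \eqref{eq:Lphi}, $L\gamma\ge K\gamma(S+\cF-n)$. Adding and dividing by $K\gamma$, we find
\[
(1-CG^{-1/2}-C/K)(S+\cF)\le n+2 .
\]
Take $K=4C$. Then either $G\le16C^2$, or $S+\cF\le2n+4$. In the second case $h$ is bounded at the point, so $G=O(S)$ is bounded there. Hence $G$ is bounded on $X$.

\emph{The Laplacian.} Let $H=\tr_gh$, so that $H\ge1/C$. The first derivatives of $\chi$ are now bounded. Its mixed second derivatives involve only the mixed second derivatives of $\phi$, so they are $O(H)$. Differentiating the equation twice and commuting derivatives gives
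\[
LH\ge\sum_{i,j,k}h^{i\bar i}h^{j\bar j}|h_{i\bar j,k}|^2-CH\cF .
\]
We have $\sum_kh_{i\bar k,k}=H_i+O(1)$. By Cauchy--Schwarz,
\[
H\sum_kh^{k\bar k}|h_{i\bar k,k}|^2\ge|H_i|^2-C|H_i| .
\]
At a maximum of $\log H-K\phi$ we have $|H_i|\le CKH$. With \eqref{eq:Lphi}, this yields
\[
(K-C-CK/H)\,\cF\le Kn ,
\]
for a new constant $C$ independent of $K$. Take $K=4C$. Then either $H\le4C$ or $\cF\le2n$. In both cases $H$ is bounded at the point, and hence on $X$.

\emph{Higher derivatives.} The bound on the Laplacian bounds $\phi$ in $C^{1,\alpha}$ for every $\alpha<1$. Thus $\chi$ and $\phi+F$, regarded as given data on $X$, are bounded in $C^\alpha$. For a complex Monge--Amp\`ere equation with H\"older continuous data, bounds on the solution and on its Laplacian imply a $C^{2,\alpha'}$ bound for some $\alpha'>0$ \cite{TWWY}. Schauder estimates then bound all higher derivatives.
\end{proof}

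\subsection{Proof of Theorem \ref{mass}}
The integration by parts in this proof is of the kind used by Demailly \cite{Dem02} for twisted holomorphic forms.

\begin{proof}
Lemma \ref{MA} with $\xi=e^b\eta$ gives $\phi$. Put $\zeta=e^{b-\phi}\eta$ and $\Theta=\theta+dd^c\phi$, so that $\Xi=\Theta+\zeta$. Since $\zeta\wedge\zeta=0$, we have $\Xi^n=\Theta^n+n\,\zeta\wedge\Theta^{n-1}$. Hence
\begin{equation}\label{eq:first}
n\int_X\zeta\wedge\Theta^{n-1}=\int_Xe^\phi\mu-\int_X\theta^n\le\int_Xe^\phi\mu .
\end{equation}

Near a point where $\lambda\ne0$, the Frobenius theorem gives $\lambda=u\,dw$, with $w$ holomorphic and $u$ a holomorphic unit. Then $\zeta=e^U\,i\,dw\wedge d\bar w$, where $U=b-\phi-\varphi+\log|u|^2$. By hypothesis,
\[
dd^cU=dd^c(b-\phi)-\nu=\sigma-\Theta .
\]
Therefore
\[
dd^c\zeta=(\sigma-\Theta)\wedge\zeta+i\,\partial U\wedge\bar\partial U\wedge\zeta .
\]
Let $S_j=\Theta^j\wedge\sigma^{n-2-j}$ for $0\le j\le n-2$. This form is closed. Although $\Theta$ need not be positive, $\zeta\wedge S_j=\zeta\wedge\Xi^j\wedge\sigma^{n-2-j}$ is a product of semipositive $(1,1)$-forms. It follows that
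\[
dd^c\zeta\wedge S_j\ge(\sigma-\Theta)\wedge\zeta\wedge S_j
\]
wherever $\lambda\ne0$. Both sides are smooth on $X$, so the inequality holds everywhere. The left side has integral zero. Thus
\[
\int_X\zeta\wedge\Theta^{j}\wedge\sigma^{n-1-j}\le\int_X\zeta\wedge\Theta^{j+1}\wedge\sigma^{n-2-j}.
\]
These inequalities for $j=0,\dots,n-2$, together with \eqref{eq:first}, give \eqref{eq:mass}.
\end{proof}

\section{Proof of Theorem \ref{pole}}\label{polesec}

We recall Kiselman's minimum principle in the form that we need.

\begin{theorem}[Kiselman \cite{Kis78}]\label{kiselman}
Let $\Omega\subset\CC$ be a domain, and let $W(z,\tau)$ be plurisubharmonic on $\Omega\times\{0<|\tau|<c\}$ and independent of $\arg\tau$. Then $\inf_\tau W(z,\tau)$ is subharmonic or identically $-\infty$.
\end{theorem}

The next lemma adapts Kiselman's attenuation of singularities \cite{Kis94}, which was globalized by Demailly \cite{Dem94}. Here the lower bound for $dd^c\phi$ degenerates in the transverse direction when $\phi$ is very negative. For $\phi$ satisfying \eqref{eq:sub} and $0<c<1$, put
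\[
\Phi(x,t)=\max\Big\{\max_{B(x,t)}\phi,\ \log t\Big\},\qquad
Q(x)=\inf_{0<t<c}\big(\Phi(x,t)-c\log t\big).
\]

\begin{lemma}\label{attenuate}
There is a constant $C$, independent of $c$, $\rho$, $\phi$ and $\lambda$, and a function $\psi$ on $X$ with $Q\le\psi\le Q+C$, such that $\psi\circ f$ is $f^*(\theta+Cc\,\omega)$-subharmonic for every tangent holomorphic curve $f$.
\end{lemma}

\begin{proof}
Choose finitely many charts $x_\alpha$, each defined on a neighborhood of $\{|x_\alpha|\le3\}$, such that the balls $\{|x_\alpha|<1\}$ cover $X$. In each chart write $\theta=dd^cv_\alpha$, trivialize $N$, and put $w_\alpha=\phi+v_\alpha$. By \eqref{eq:sub},
\[
dd^cw_\alpha\ge-Ce^{-w_\alpha}\,i\lambda\wedge\bar\lambda .
\]
For $|x|<2$ and $0<t<1$, define
\[
W_\alpha(x,t)=\max\Big\{\max_{|y|\le t}w_\alpha(x+y),\ \log t\Big\}+Kt(1+|x|^2).
\]
We claim that, for a large fixed $K$, the function $W_\alpha(f(z),|\tau|)$ is plurisubharmonic in $(z,\tau)$ for every tangent $f$ with values in $\{|x|<2\}$.

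Fix $y$ with $|y|\le1$, and let $w(z,\tau)=w_\alpha(f(z)+\tau y)$. Write $\lambda=\sum_j\lambda_j\,dx_j$. Since $f$ is tangent, the pullback of $\lambda$ under $(z,\tau)\mapsto f(z)+\tau y$ is
\[
\sum_j\big(\lambda_j(f+\tau y)-\lambda_j(f)\big)\,df_j+\sum_j\lambda_j(f+\tau y)\,y_j\,d\tau .
\]
The coefficients in the first sum are $O(|\tau|)$. Hence, on the open set where $w>\log|\tau|-1$,
\[
dd^cw\ge-C\big(|\tau|\,dd^c|f|^2+|\tau|^{-1}dd^c|\tau|^2\big).
\]
Locally $|\tau|(1+|f|^2)=|\sqrt\tau|^2+|\sqrt\tau f|^2$. Because $|f|<2$, its Levi form is at least a fixed positive multiple of the form in parentheses. So $w+K|\tau|(1+|f|^2)$ is plurisubharmonic on that open set when $K$ is large. Near every other point, $\max\{w,\log|\tau|\}=\log|\tau|$. Thus $\max\{w,\log|\tau|\}+K|\tau|(1+|f|^2)$ is plurisubharmonic everywhere. Its supremum over $y$ is continuous, and the claim follows.

Put
\[
V_\alpha(x)=\inf_{0<t<c}\big(W_\alpha(x,t)-c\log t\big).
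\]
This is finite and continuous, since $w_\alpha$ is bounded. By Theorem \ref{kiselman}, $V_\alpha\circ f$ is subharmonic for every tangent $f$.

We now compare the charts. There is a fixed $\Lambda\ge1$ such that
\[
\Phi(x,t/\Lambda)-Ct\le W_\alpha(x,t)-v_\alpha(x)\le\Phi(x,\Lambda t)+Ct .
\]
Indeed, it suffices that $\Lambda$ bound the distortion of distances in the charts and that $\log\Lambda\ge\max|v_\alpha|$. Subtract $c\log t$ and take the infimum over $t<c$. Rescaling $t$ changes $c\log t$ by $c\log\Lambda$. It shrinks the range of the infimum on the left and enlarges it on the right. Hence
\[
|V_\alpha-v_\alpha-Q|\le C_0c
\]
for a fixed $C_0>0$. Define
\[
\psi=\max_{\alpha:\ |x_\alpha|<2}\big(V_\alpha-v_\alpha+C_0c\,(2-|x_\alpha|^2)\big).
\]
The term with index $\alpha$ is at least $Q$ where $|x_\alpha|\le1$, and is less than $Q$ where $|x_\alpha|^2>3$. So no term contributes near the boundary of its domain, and $Q\le\psi\le Q+3C_0$. Along a tangent curve each term is subharmonic with respect to $\theta+C_0c\,dd^c|x_\alpha|^2$. This proves the lemma.
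\end{proof}

\begin{proof}[Proof of Theorem \ref{pole}]
With $C$ as in Lemma \ref{attenuate}, fix $c\in(0,1)$ so small that $c\kappa+Cc\,\omega\le\omega$. Put $\theta'=\theta+Cc\,\omega$. Then
\begin{equation}\label{eq:forms}
\theta'-(1-c)\kappa\le\nu+2\omega .
\end{equation}
The function $|s|^2$ is Lipschitz and $\phi\le g_\rho$. Taking $t=\frac c2e^{g_\rho(x)}$ in the definition of $Q(x)$, we get
\begin{equation}\label{eq:obstacle}
\psi\le(1-c)g_\rho+C_2,
\end{equation}
where $C_2$ is independent of $\rho$ and $\phi$.

Since $a\in\mathcal B$, there is a tangent disc $f$ with center $a$ and
\[
T(f,\nu+2\omega)+C_2<\log\delta .
\]
Work on an open disc $\DD'\supset\overline\DD$ on which $f$ is defined. There write $f^*\theta'=dd^cv$ and $\log|s\circ f|^2=\log|s_f|^2-v'$, where $s_f$ is a holomorphic function and $dd^cv'=f^*\kappa$.

Let $U_\rho$ be the largest subharmonic minorant on $\DD'$ of the continuous function $v+(1-c)g_\rho\circ f+C_2$. It does not depend on $\phi$. By Lemma \ref{attenuate} and \eqref{eq:obstacle}, we have $\psi\circ f+v\le U_\rho$. In particular,
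\[
Q(a)\le U_\rho(0)-v(0).
\]
As $\rho\downarrow0$, the functions $U_\rho$ decrease to a function $U$ that is subharmonic or identically $-\infty$. Away from the zeros of $s_f$,
\[
U-(1-c)\log|s_f|^2\le v-(1-c)v'+C_2 .
\]
If $U\not\equiv-\infty$, the left side therefore extends to a subharmonic function on $\DD'$. Apply the mean value inequality at $0$, and then Jensen's formula and \eqref{eq:forms}. In either case we obtain
\[
U(0)-v(0)\le(1-c)\log|s(a)|^2+T\big(f,\theta'-(1-c)\kappa\big)+C_2<\log\delta .
\]

Hence, for all sufficiently small $\rho$, every $\phi$ satisfying \eqref{eq:sub} has $Q(a)<\log\delta$. This means that there is $t\in(0,c)$ with
\[
\max\Big\{\max_{B(a,t)}\phi,\ \log t\Big\}<c\log t+\log\delta .
\]
The first entry gives $\phi\le c\log t$ on $B(a,t)$. The second gives $t^{1-c}<\delta$, and so $t<\delta$.
\end{proof}

\end{document}
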